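\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}
\title[Blow-up for the Boussinesq system with vertical diffusion]
{Finite time blow-up for the two-dimensional Boussinesq system
with vertical diffusion of almost second order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
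We consider the inviscid Boussinesq system on the two-dimensional torus, with
thermal diffusion in the \emph{vertical} direction only and with smooth forces.
We construct solutions that blow up in finite time when the diffusion is
$|\pa_y|^\beta$ for any $\beta\in[1,2)$, and even when it is weaker than
$-\pa_y^2$ by only a power of a logarithm. The velocity and the temperature
stay bounded, the temperature loses every modulus of continuity, and the
$L^p$ norm of the vorticity tends to infinity for all $p>1$. The order two is
the exact threshold for singularities of this kind: for the diffusion
$-\pa_y^2$, we prove that the enstrophy is bounded as long as the vertical
velocity is.
\end{abstract}
\maketitle

\section{Introduction}

The Boussinesq system models an incompressible fluid set in motion by the
buoyancy of a scalar that it carries. Without viscosity, and in dimension two,
it takes the form
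\begin{equation}\label{eq:B}
\begin{cases}
\pa_t\theta+u\cdot\nabla\theta+\mathcal M\theta=g,\\
\pa_tu+u\cdot\nabla u+\nabla\Pi=\theta\,e_2+f,\\
\dv u=0.
\end{cases}
\end{equation}
Here $u=(u^1,u^2)$ is the velocity, $\theta$ the temperature, $e_2=(0,1)$,
and $f,g$ are given forces. The operator $\mathcal M$ accounts for thermal
diffusion. We write $(x,y)$ for the space variable and
$\omega=\pa_xu^2-\pa_yu^1$ for the vorticity. Our results are set on
$\T^2$, with $\T=\R/2\pi\Z$.

If $\mathcal M=0$, smooth solutions may blow up. This was proved by Chen and
Hou \cite{CH} in the presence of a boundary. Without boundary, it was proved
by Alp\"oge and Buckmaster \cite{AB} with smooth forces, following the
program of C\'ordoba and Mart\'inez-Zoroa \cite{CM}, and then by Chen, Hou
and Xiang \cite{CHX} without forces (see also \cite[Theorem 1.4]{SWZ}).
On the other hand, isotropic diffusion of order one already prevents
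singularities. For $\mathcal M=(-\Delta)^{\beta/2}$, the unforced system in the
plane is globally well-posed if $\beta=2$ \cite{Chae}, if $1<\beta<2$
\cite{HZ} and if $\beta=1$ \cite{HKR}.

Danchin and Paicu \cite{DP} showed that the horizontal diffusion
$\mathcal M=-\kappa\pa_x^2$ is also sufficient. Their proof needs the
diffusion to be perpendicular to the buoyancy force, and they asked whether
diffusion in one direction is of any help when this fails. For
$\mathcal M=-\kappa\pa_y^2$, global regularity is known if a vertical viscosity
is added (Cao and Wu \cite{CW}, Li and Titi \cite{LT}). With vertical diffusion
alone only partial results are available (see \cite{ACSWXY}), and to our
knowledge neither global regularity nor blow-up has been proved for any order
$\beta\geq1$.

We show here that vertical diffusion does not prevent blow-up, however close
to two its order may be. We take $\mathcal M=m(D_y)$, where the symbol
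$m:\Z\to\R_+$ is even, nondecreasing on $\N$, and satisfies for some $c_0>0$
\begin{equation}\label{eq:m}
c_0|k|\leq m(k)\leq\frac{k^2}{c_0\log^q(2+|k|)}\quad\hbox{for all }k\in\Z.
\end{equation}
Whatever $q>0$, this includes $m(k)=\kappa|k|^\beta$ with $1\leq\beta<2$, as
well as $m(k)=\kappa k^2/\log^q(e^q+|k|)$, for all $\kappa>0$.

\begin{theorem}\label{th:1}
There is an absolute constant $q>0$ with the following property. Let $m$
satisfy \eqref{eq:m} and let $T>0$. There exist forces
$f,g\in C^\infty([0,T]\times\T^2)$, vanishing to infinite order at $t=T$, such
that System \eqref{eq:B} with $\mathcal M=m(D_y)$ and zero initial data has a
smooth bounded solution $(\theta,u)$ on $[0,T)\times\T^2$ satisfying
$$
\lim_{t\to T}\|\omega(t)\|_{L^p}=+\infty\quad\hbox{for all }p\in(1,\infty].
$$
In addition, there are sequences $t_n\to T$ and $x_n\to0$ such that
$$
\theta(t_n,0,y)-\theta(t_n,x_n,y)\geq1/2\quad\hbox{for all }y\in\T.
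$$
\end{theorem}

Smooth solutions are unique by the usual $L^2$ estimate, so $T$ is the
lifespan. Note that even the enstrophy bound, which is the first step in
\cite{DP}, fails. Our second result says that such a singularity cannot occur
at the order two.

\begin{theorem}\label{th:2}
Let $\mathcal M=-\kappa\pa_y^2$ with $\kappa>0$, let
$f,g\in C^\infty([0,T]\times\T^2)$ and let $(\theta,u)$ be a smooth solution of
\eqref{eq:B} on $[0,T)\times\T^2$. Then, for all $t<T$,
$$
\|\omega(t)\|_{L^2}^2+\|\nabla\theta(t)\|_{L^2}^2\leq
C\exp\Bigl(C\int_0^t\|u^2\|_{L^\infty}^2\,d\tau\Bigr),
$$
where $C$ depends only on $\kappa$, $T$, the forces and the initial data.
\end{theorem}

A bound of this form was obtained in \cite{ACW} in the presence of vertical
viscosity. The point of Theorem \ref{th:2} is that no viscosity is needed.

\begin{remark}
For $\mathcal M=|\pa_y|^\beta$ with $1\leq\beta\leq2$, the enstrophy of a
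bounded, smoothly forced solution can thus blow up if and only if $\beta<2$.
We do not settle global regularity for $\beta=2$: in particular, a singularity
with unbounded velocity is not ruled out. Our construction also uses the forces
and the periodicity in $y$ in an essential way.
\end{remark}

Let us describe the mechanism, which differs from the wave amplification of
\cite{AB,CHX}. For any functions $\Theta$ and $V$ of $x$, the \emph{free shear flow}
\begin{equation}\label{eq:shear}
\theta=\Theta(x),\qquad u=\bigl(V(x)+(t-t_0)\Theta(x)\bigr)e_2
\end{equation}
solves the unforced system. We call $(\Theta,V)$ its state at time $t_0$.
A hot column of width $h$ therefore drives a jet of the same width. Suppose
now that the whole pattern is displaced horizontally by a small travelling wave
$\zeta\cos P(y-ct)$. The horizontal velocity has amplitude $(c-V)P\zeta$.
Together with the vertical diffusion, it produces a horizontal dispersion of the
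kind discovered by Taylor \cite{Taylor}, with coefficient
$$
D(x)\approx\bigl(c-V(x)\bigr)^2\zeta^2\,\frac{P^2}{2m(P)}\cdotp
$$
We take $c$ slightly above $\max V$. Then there is no critical layer, and $D$
almost vanishes on the axis of the jet. The flanks of the column are washed
away, while a much thinner core keeps its temperature. We switch the wave off,
wait for the core to drive a thinner jet, and start again.

As $\zeta\ll h$ and $V$ is bounded, the wave has to act for a time larger than
$m(P)/P^2$. This is why the process can be completed in finite time only if
$\mathcal M$ is weaker than $-\pa_y^2$. At the $n$-th step we shall have
$P=2^n$ and $h\leq n^{-n}$, so that the force driving the wave, of size
$\zeta P^2$ and frequency $P$, is small in every $C^k$. As in \cite{CM,AB}, the
equations are solved to an increasing order and the remainder is put into the
forces. All the losses in this procedure will be powers of $n$, that is, of
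$\log P$.

Theorem \ref{th:1} is proved in Section \ref{s:weak} and Theorem \ref{th:2} in
Section \ref{s:full}. The linear estimates are gathered in the appendix.

Throughout Section \ref{s:weak} and the appendix, the integer $n$ is large
depending on $c_0$, and $o(1)$ refers to $n\to\infty$. Multiplicative constants
$C$ may depend on $c_0$, but the exponent in $n^C$ never does.

\section{The case of a weakened vertical diffusivity}\label{s:weak}

We first define a class of shear flows and state the effect of one wave on
them. In Subsection \ref{ss:sharp} we deduce that the class is reproduced at a
smaller scale. The wave is constructed in Subsection \ref{ss:wave}, and the
steps are put together in Subsection \ref{ss:end}.

\subsection{Profiles and the effective diffusion}

We identify $\T$ with $[-\pi,\pi]$ and set $\rho_n=n^{-14}$. The absolute
constant $A$ below is fixed in Lemma \ref{l:linear}.

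\begin{definition}
A pair $(\Theta,V)$ of real even trigonometric polynomials is a \emph{profile of
rank $n$ and width $h$} if $n^{-50n}\leq h\leq n^{-n}$ and the following holds.
\begin{itemize}
\item[(P1)] Both $\|\Theta\|_{L^\infty}+\|\Theta'\|_{L^1}$ and
$\|V\|_{L^\infty}+\sup_{|I|=2^{-n}}\|V'\|_{L^1(I)}$ are at most $10-n^{-1/2}$,
where $I$ ranges over intervals.
\item[(P2)] $\|V'\|_{L^\infty}\leq n^{1300}/h$, and $\Theta,V$ have degree at most
$n^A/h$.
\item[(P3)] $V(0)-V(x)\geq\rho_n\min(1,x^2/h^2)$ on $\T$, and
$V(0)-V(x)\leq4\rho_nx^2/h^2$ for $|x|\leq h$.
\item[(P4)] $\Theta(0)\geq\frac34+n^{-1/2}$, $|\Theta(x)-\Theta(0)|\leq x^2/h^2$
on $\T$, and $\Theta(x)\leq\frac14-n^{-1/2}$ for $|x|\geq n^{14}h$.
\end{itemize}
\end{definition}

Given such a profile, we set
\begin{gather*}
P=2^n,\qquad \chi=m(P)/P\geq c_0,\qquad \eta=n^{-94},\qquad b=n^{-40}h,\\
c=V(0)+\eta,\qquad w=c-V,
\end{gather*}
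so that $\eta\leq w\leq21$. The shape of the wave will be given by the periodic
solution of
\begin{equation}\label{eq:Z}
-(w^2Z')'+P^2w^2Z=P^2.
\end{equation}
It is even, and $21^{-2}\leq Z\leq\eta^{-2}$ by the maximum principle. Each
interval of length $1/P$ contains a point where $|Z'|\leq P\eta^{-2}$, so
\eqref{eq:Z} gives $|Z'|\leq n^CP$. Since $Ph\leq(2/n)^n$, it follows that
$Z=(1+o(1))Z(0)$ for $|x|\leq n^{20}h$. We define
\begin{equation}\label{eq:d}
d=\frac{w^2Z^2}{2(1+w^2/\chi^2)},\qquad D=b^2\frac{d}{d(0)},\qquad
L=\pa_xD\pa_x,\qquad S_\sigma=e^{\sigma L}.
\end{equation}
By (P3) and the above, we have $n^{-600}\leq D/b^2\leq n^{600}$ on $\T$, and
\begin{equation}\label{eq:D}
\begin{gathered}
D=(1+o(1))\,b^2\frac{w^2}{\eta^2}\quad\hbox{with}\quad
1+\frac{x^2}{b^2}\leq\frac w\eta\leq1+\frac{4x^2}{b^2}\qquad\hbox{if }|x|\leq h,\\
D\geq C^{-1}n^{80}h^2\qquad\hbox{if }h\leq|x|\leq n^{20}h.
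\end{gathered}
\end{equation}
The next statement says that the Boussinesq system can carry out the
one-dimensional diffusion $S_\sigma$ in a short time, with a very small force.

\begin{proposition}\label{p:wave}
Assume that $q$ is larger than some absolute constant. Let $(\Theta,V)$ be a
profile of rank $n$ and width $h$, and let $n^{-3}\leq\sigma\leq n^3$. There
exist $t_*\in(0,n^{-2}]$ and a smooth solution $(\theta,u)$ of \eqref{eq:B} on
$[0,t_*]$, with forces $f,g$, such that:
\begin{itemize}
\item[(i)] Near $t=0$ and near $t=t_*$ it is a free shear flow and $f=g=0$.
Its state at $0$ is $(\Theta,V)$. Its state $(\Theta^\sharp,V^\sharp)$ at $t_*$
consists of even trigonometric polynomials of degree at most $n^{A+4}/h$.
\item[(ii)] For $R_1=\Theta^\sharp-S_\sigma\Theta$ and $R_2=V^\sharp-V$,
$$
\sum_{i=0}^2h^i\|\pa_x^i(R_1,R_2)\|_{L^\infty}+\|R_1'\|_{L^1}
+\sup_{|I|=2^{-n}}\|R_2'\|_{L^1(I)}\leq n^{-100}.
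$$
\item[(iii)] $|\theta|\leq11$ and $|u-Ve_2|\leq n^{-100}$ on $[0,t_*]\times\T^2$.
\item[(iv)] For each $k$, we have $\|(f,g)\|_{C^k([0,t_*]\times\T^2)}\leq2^{-n}$
once $n$ exceeds a number depending only on $k$ and $c_0$.
\end{itemize}
\end{proposition}

\subsection{Sharpening a profile}\label{ss:sharp}

We admit Proposition \ref{p:wave} for the moment. The time $\sigma$ will be
chosen so that the diffusion has just begun to reach the top of the column.
Little height is then lost, and the new top is a nondegenerate maximum.

\begin{proposition}\label{p:sharp}
Let $(\Theta,V)$ be a profile of rank $n$ and width $h$. One can choose
$\sigma$ in Proposition \ref{p:wave} so that
$(\Theta^\sharp,V^\sharp+n^{-2}\Theta^\sharp)$ is a profile of rank $n+1$ and of
some width $h_+\in[n^{-49}h,n^{-42}h]$.
\end{proposition}

\begin{proof}
Let $x_-=n^{-20}h$, $x_+=n^{20}h$ and $\Lambda(x)=\int_0^{|x|}z\,dz/D(z)$. Then
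$L\Lambda=1$ on $(-\pi,\pi)$. From \eqref{eq:D} we get $\Lambda(b)\geq1/52$ and,
for $|x|\leq x_+$,
\begin{equation}\label{eq:Lambda}
\Lambda(x)\leq C\frac{x^2}{b^2},\qquad
\Lambda(x_+)-\Lambda(x)\leq\frac C{1+x^2/b^2}+Cn^{-40}.
\end{equation}
A smooth even function $F$ satisfies $DF'(x)=\int_0^xLF$, whence
\begin{equation}\label{eq:osc}
|F(x)-F(x')|\leq\|LF\|_{L^\infty}|\Lambda(x)-\Lambda(x')|.
\end{equation}
Finally, as $\log(1/h)\leq50\,n\log n$, Lemma \ref{l:analytic} of the appendix gives
\begin{equation}\label{eq:an}
\|LS_\sigma\|_{L^\infty\to L^\infty}\leq n^2/\sigma\quad\hbox{for }\sigma\geq n^{-4}.
\end{equation}
In what follows $F_\sigma=S_\sigma\Theta$.

\subsubsection*{1. Comparison with a column that has a single top}
Let $n^{-3}\leq\sigma\leq n^3$. Put $\ell_0=\frac14-n^{-1/2}$ and
$H=(\Theta-\ell_0)_+1_{|x|>x_-}$. Let $\bar H$ be constant on
$\{x_-<|x|\leq x_+\}$, zero elsewhere, and have the same integral as $H$.
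By (P4), $H$ is supported in $|x|\leq n^{14}h$, so $\bar H\leq Cn^{-6}$.
The function
$$
\psi(x)=\int_0^{|x|}\frac1{D(z)}\int_0^z(H-\bar H)\,dz'\,dz
$$
vanishes for $|x|\leq x_-$ and is constant for $|x|\geq x_+$. It solves
$L\psi=H-\bar H$, and $|\psi|\leq Cn^{-40}$ by \eqref{eq:Lambda}. Now define
$$
\Theta_*=\Theta(0)\ \hbox{ for }|x|\leq x_-,\qquad
\Theta_*=\min(\Theta,\ell_0)+\bar H\ \hbox{ for }|x|>x_-.
$$
By (P4) we have $|\Theta-\Theta_*-L\psi|\leq n^{-40}$. Hence \eqref{eq:an} yields
\begin{equation}\label{eq:close}
\|F_\sigma-S_\sigma\Theta_*\|_{L^\infty}\leq Cn^{-35}.
\end{equation}
The function $S_\sigma1_{|x|\leq x_-}$ is even and nonincreasing on $[0,\pi]$,
and has integral $2x_-$. So it is at most $n^{-40}$ for $|x|\geq x_+$. For
$|x|\leq x_+$ we bound it by means of \eqref{eq:Lambda}--\eqref{eq:an}. Since
$\Theta_*\leq\ell_0+Cn^{-6}+10\cdot1_{|x|\leq x_-}$, we obtain
\begin{equation}\label{eq:tail}
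F_\sigma(x)\leq\ell_0+Cn^{-6}+\frac{Cn^2}{\sigma(1+x^2/b^2)}\quad\hbox{on }\T.
\end{equation}

\subsubsection*{2. The choice of $\sigma$}
Let $\delta(\sigma)=\Theta(0)-F_\sigma(0)$. By \eqref{eq:tail},
$\delta(n^3)>1/3$. On the other hand, the maximum principle on $|x|\leq b$ shows
that, for a large constant $C$ and all $\sigma\geq0$,
$$
F_\sigma(x)\geq\Theta(0)-n^{-80}-C(\Lambda(x)+\sigma).
$$
So $\delta(n^{-3})<n^{-2}$. Apply the mean value theorem, in the variable
$\log\sigma$, between $n^{-3}$ and the first later time at which
$\delta=2n^{-2}$. This provides $\sigma\in[n^{-3},n^3]$ such that
\begin{equation}\label{eq:k}
\delta(\sigma)\leq2n^{-2}\quad\hbox{and}\quad
k:=\sigma\delta'(\sigma)=-\sigma LF_\sigma(0)\geq n^{-3}.
\end{equation}
We fix this $\sigma$ and write $F=F_\sigma$. By \eqref{eq:an}, $k\leq10n^2$.

\subsubsection*{3. The shape of the new top}
Define $h_+$ by $h_+^2=4\rho_{n+1}n^2\sigma b^2/k$. Then
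$n^{-9}b\leq h_+\leq n^{-2}b$, which is the announced range. By
\eqref{eq:an}, $\|L^2F\|_{L^\infty}\leq Cn^4/\sigma^2$. Applying \eqref{eq:osc} to $LF$
and integrating twice, we find
$$
F(0)-F(x)=\frac{k\Lambda(x)}\sigma+O\Bigl(\frac{n^4\Lambda(x)^2}{\sigma^2}\Bigr).
$$
For $|x|\leq h_+$ we have $\Lambda(x)=(1+o(1))x^2/(2b^2)$ and
$n^4\Lambda(x)/(\sigma k)\leq Cn^6\rho_{n+1}/k^2\leq Cn^{-2}$. Therefore
\begin{equation}\label{eq:top}
n^{-2}\bigl(F(0)-F(x)\bigr)=(2+o(1))\,\rho_{n+1}x^2/h_+^2\quad\hbox{for }|x|\leq h_+.
\end{equation}
We claim that $F_*:=S_\sigma\Theta_*$ satisfies $F_*(x)\leq F_*(h_+)$ for
$x\in[h_+,\pi]$. Otherwise, take $\ell$ with $F_*(h_+)<\ell<F_*(x)$. By
\eqref{eq:close}--\eqref{eq:top}, $F_*(\pi)<1/2<F_*(h_+)$. Being even, $F_*-\ell$
then changes sign at least four times on $\T$. But $\Theta_*-\ell$ changes sign
only twice, and by Sturm's theorem (see \cite{An}) the number of sign changes of a
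solution to $\pa_\sigma F=LF$ cannot increase. This proves the claim. With
\eqref{eq:close} it gives
\begin{equation}\label{eq:out}
n^{-2}\bigl(F(0)-F(x)\bigr)\geq(2-o(1))\,\rho_{n+1}\quad\hbox{for }|x|\geq h_+.
\end{equation}

\subsubsection*{4. The properties of rank $n+1$}
The condition on the width is clear. We use (ii) of Proposition \ref{p:wave}
repeatedly. In particular, $R_1$ and $R_2$ being even,
$$
|R_j(x)-R_j(0)|\leq2n^{-100}\min(1,x^2/h^2).
$$
Note also that $n^{-2}=o\bigl(n^{-1/2}-(n+1)^{-1/2}\bigr)$.

Property (P1) holds because $S_\sigma$ increases neither the $L^\infty$ norm nor
the total variation. For (P2), each interval of length $b$ contains a point where
$|F'|\leq20/b$, and $|(DF')'|\leq10n^5$. So $|F'|\leq Cn^{1200}/b$. Since
$h_+\leq n^{-2}b=n^{-42}h$, both parts of (P2) follow.

Property (P3) follows from \eqref{eq:top} and \eqref{eq:out}, since $V(0)-V(x)$ is
nonnegative on $\T$ and is $o(\rho_{n+1})x^2/h_+^2$ for $|x|\leq h_+$.

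The first part of (P4) comes from \eqref{eq:k}. For the second,
\eqref{eq:Lambda}--\eqref{eq:an} give
$$
|F(x)-F(0)|\leq\frac{Cn^2x^2}{\sigma b^2}\leq Cn^{-7}\frac{x^2}{h_+^2}
\quad\hbox{for }|x|\leq x_+,
$$
and the final bound is trivial for $|x|\geq x_+$. Lastly, $|x|\geq(n+1)^{14}h_+$
implies $|x|\geq n^5b$, and then $F(x)\leq\ell_0+Cn^{-5}$ by \eqref{eq:tail}.
\end{proof}

\subsection{Construction of the wave}\label{ss:wave}

This subsection contains the proof of Proposition \ref{p:wave}.

\subsubsection*{1. The rescaled equations}
Let $\e$ be a negative power of $n$, to be chosen in Step 3, and set
$$
N=\frac{n^A}h,\qquad\mu=\frac PN,\qquad\gamma=\frac\e\chi,\qquad
t_*=\frac1{\e\gamma P}=\frac{m(P)}{\e^2P^2}\cdotp
$$
We use the variables $X=Nx\in\R/2\pi N\Z$, $\vp=P(y-ct)\in\T$ and
$s=t/t_*\in[0,1]$. We write $\langle F\rangle$ for the average in $\vp$, and
\begin{gather*}
F_{\ne}=F-\langle F\rangle,\qquad\{F,G\}=F_XG_\vp-F_\vp G_X,\\
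\nabla_\mu=(\pa_X,\mu\pa_\vp),\qquad\dv_\mu=\nabla_\mu\cdot\,,\qquad
\Delta_\mu=\dv_\mu\nabla_\mu.
\end{gather*}
We look for a solution of the form
\begin{equation}\label{eq:ansatz}
u=\bigl(-\e\mu\Phi_\vp,\ V+W+\e\Phi_X\bigr),\qquad\theta=\bar\theta+\gamma\vt,
\end{equation}
where $W,\bar\theta$ depend on $(s,X)$ only and
$\langle\Phi\rangle=\langle\vt\rangle=0$. Then $\dv u=0$ and
$$
\pa_t+u\cdot\nabla=P\bigl(\e\gamma\pa_s+(W-w)\pa_\vp+\e\{\Phi,\cdot\}\bigr),\qquad
\omega=N\bigl((W-w)_X+\e\Delta_\mu\Phi\bigr).
$$
Three linear operators appear: the Rayleigh operator
$$
\cR\Phi=w\Delta_\mu\Phi-w_{XX}\Phi=\dv_\mu\bigl(w^2\nabla_\mu(\Phi/w)\bigr),
$$
the operator $L_d=\pa_Xd\,\pa_X$, and the operator $K$ that multiplies the
coefficient of $e^{ij\vp}$, $j\neq0$, by
$$
K_j(X)=\frac\chi{m(jP)/P-ijw(X)}\cdotp
$$
We have $S_\sigma=e^{\varsigma L_d}$ with $\varsigma=\sigma b^2N^2/d(0)$. Let
$r_0=n^3$. Choose $a\in C_c^\infty((0,1/2))$ such that
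$$
\int a^2\,ds=\varsigma,\qquad|a^{(i)}|\leq C\sqrt\varsigma\,(Cr_0)^i\quad\hbox{for }i\leq r_0.
$$
Such a function is obtained in the classical way, by convolving the indicator of
an interval with $r_0$ mollifiers of width comparable to $1/r_0$. The leading wave and
the force that drives it are
\begin{equation}\label{eq:f0}
\Phi_0=a(s)\,wZ\cos\vp,\qquad f_0=-\e\,a(s)\frac{P^2}N\cos\vp\ e_1,
\end{equation}
with $e_1=(1,0)$. Indeed \eqref{eq:Z} means that $\cR\Phi_0=-a\mu^2\cos\vp$, so that
$\operatorname{curl}f_0=-\e PN\pa_\vp\cR\Phi_0$.

Consider \eqref{eq:B} with $f=f_0$ and $g=0$. We take the average and the
fluctuation of the temperature equation, the average of the equation for $u^2$,
and the fluctuation of the vorticity equation. After division by $t_*^{-1}$,
$\e P$, $t_*^{-1}$ and $\e PN$ respectively, they read
\begin{equation}\label{eq:sys}
\begin{cases}
\bar\theta_s=\pa_X\langle\Phi_\vp\vt\rangle,\\
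K^{-1}\vt=\Phi_\vp\bar\theta_X-\mathcal N,\\
W_s=t_*\bar\theta+\e\gamma^{-1}\pa_X\langle\Phi_\vp\Phi_X\rangle,\\
\pa_\vp\cR(\Phi-\Phi_0)=\dv_\mu G,
\end{cases}
\end{equation}
where
\begin{align*}
\mathcal N&=\chi^{-1}\bigl(\e\gamma\vt_s+W\vt_\vp+\e\{\Phi,\vt\}_{\ne}\bigr),\\
G&=\e\gamma\nabla_\mu\Phi_s+\pa_\vp(W\nabla_\mu\Phi-\Phi\nabla_\mu W)
+\e\{\Phi,\nabla_\mu\Phi\}_{\ne}-\frac\gamma{\e P}\vt\,e_1.
\end{align*}
We have used $\langle\{\Phi,F\}\rangle=-\pa_X\langle\Phi_\vp F\rangle$ and
$\{\Phi,\Delta_\mu\Phi\}=\dv_\mu\{\Phi,\nabla_\mu\Phi\}$.

The coefficient $d$ of \eqref{eq:d} comes from the identity
\begin{equation}\label{eq:taylor}
\bigl\langle\pa_\vp\Phi_0\,K(\pa_\vp\Phi_0\,\bar\theta_X)\bigr\rangle
=\tfrac12a^2w^2Z^2(\operatorname{Re}K_1)\,\bar\theta_X=a^2d\,\bar\theta_X.
\end{equation}
The factor $\e\gamma^{-1}=\chi$ in the third equation may be exponentially large in
$n$. It is removed by parity. If $\Phi=E+\gamma O$, with $E$ even and $O$ odd in
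$\vp$, then
\begin{equation}\label{eq:parity}
\gamma^{-1}\langle\Phi_\vp\Phi_X\rangle=\langle E_\vp O_X+O_\vp E_X\rangle.
\end{equation}
Moreover $G=G_0+\gamma G_1$, where
\begin{align*}
G_0&=\pa_\vp(W\nabla_\mu E-E\nabla_\mu W)+\e\{E,\nabla_\mu E\}_{\ne},\\
G_1&=\e\nabla_\mu\Phi_s+\pa_\vp(W\nabla_\mu O-O\nabla_\mu W)
+\e\bigl(\{E,\nabla_\mu O\}+\{O,\nabla_\mu\Phi\}\bigr)_{\ne}-\frac{\vt\,e_1}{\e P},
\end{align*}
and $\dv_\mu G_0$ is odd in $\vp$.

\subsubsection*{2. Norms and linear estimates}
Besides $L^1(dX)$ and $L^\infty$ we use the norm
$\|F\|_{L^*}=\sup_{|I|=1/\mu}\int_I|F|\,dX$. For $p\in\{1,*,\infty\}$ and
$F=\sum_jF_j(s,X)e^{ij\vp}$, we set $|F|_p=\sum_j\sup_s\|F_j(s)\|_{L^p}$ and
$$
\|F\|_{p,r}=\sum_{\alpha_1+\alpha_2+2\alpha_3\leq r}
\frac{|\pa_X^{\alpha_1}\pa_\vp^{\alpha_2}(\lambda\pa_s)^{\alpha_3}F|_p}
{\alpha_1!\,\alpha_2!\,\alpha_3!},
$$
where $\lambda$ is a negative power of $n$ given by Lemma \ref{l:linear}. The
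following rules are immediate:
\begin{equation}\label{eq:rules}
\begin{gathered}
\|FG\|_{p,r}\leq\|F\|_{\infty,r}\|G\|_{p,r},\qquad
\|F\|_{*,r}\leq\|F\|_{1,r},\\
\|F\|_{\infty,r}\leq\|F_X\|_{*,r}+\mu\|F\|_{*,r},\qquad
\bigl\|\textstyle\int_0^sF\bigr\|_{p,r}\leq2\|F\|_{p,r},\\
\|F_X\|_{p,r-1},\ \|F_\vp\|_{p,r-1},\ \|\lambda F_s\|_{p,r-2}\leq r\|F\|_{p,r}.
\end{gathered}
\end{equation}
In particular $\|\Phi\|_{\infty,r}\leq C\|\nabla_\mu\Phi\|_{*,r}$ if
$\langle\Phi\rangle=0$. The next lemma is proved in the appendix.

\begin{lemma}\label{l:linear}
There are absolute constants $A$, $A'$ and $C$ such that, with $\lambda=n^{-A'}$,
the following holds for all $r\leq r_0$.
\begin{itemize}
\item[(a)] If $\langle G\rangle=0$, the equation $\cR\Phi=\dv_\mu G$ has a unique
solution with $\langle\Phi\rangle=0$, and
$\|\nabla_\mu\Phi\|_{*,r}\leq n^C\|G\|_{*,r}$.
\item[(b)] If $\langle F\rangle=0$, then $\|KF\|_{1,r}\leq2\|F\|_{1,r}$.
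\item[(c)] The solution $F(s,X)$ of $F_s-a^2L_dF=H$, $F|_{s=0}=0$, satisfies
$\|F\|_{1,r}\leq n^C\|H\|_{1,r}$.
\item[(d)] With $\theta_0(s)=\exp\bigl((\int_0^sa^2)L_d\bigr)\Theta$, we have
$$\|\nabla_\mu\Phi_0\|_{*,r_0}+\|\theta_0\|_{\infty,r_0-1}
+\|\pa_X\theta_0\|_{1,r_0-1}\leq n^C.$$
\end{itemize}
\end{lemma}

Note that $\theta_0(1)=S_\sigma\Theta$, and that $\e$ plays no role in the lemma.

\subsubsection*{3. The iteration}
Our unknown is $U=(W,E_1,O,\vt_1,\theta_1)$. Here $W,\theta_1$ do not depend on
$\vp$, the other three have zero average, $E_1$ is even and $O$ is odd in $\vp$.
It determines the fields in \eqref{eq:ansatz} by
$$
E=\Phi_0+E_1,\qquad\Phi=E+\gamma O,\qquad\bar\theta=\theta_0+\theta_1,\qquad
\vt=K(\pa_\vp\Phi_0\,\bar\theta_X)+\vt_1.
$$
By \eqref{eq:taylor} and \eqref{eq:parity}, System \eqref{eq:sys} is satisfied if
$U=\cT U$, where $\cT U=(\hat W,\hat E_1,\hat O,\hat\vt_1,\hat\theta_1)$ is defined by
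\begin{align*}
\hat W&=\int_0^s\bigl(t_*\bar\theta+\e\,\pa_X\langle E_\vp O_X+O_\vp E_X\rangle\bigr)\,ds',\\
\hat E_1+\gamma\hat O&=\cR^{-1}\dv_\mu\pa_\vp^{-1}G,\\
\hat\vt_1&=K\bigl((\Phi-\Phi_0)_\vp\,\bar\theta_X-\mathcal N\bigr),\\
\hat\theta_1&=(\pa_s-a^2L_d)^{-1}\pa_X
\bigl\langle(\Phi-\Phi_0)_\vp\,\vt+\pa_\vp\Phi_0\,\vt_1\bigr\rangle.
\end{align*}
The operator $\cR$ preserves parity in $\vp$ and $\dv_\mu G_0$ is odd. Hence
$\hat O$ is the odd part of $\cR^{-1}\dv_\mu\pa_\vp^{-1}G_1$, and no negative power
of $\gamma$ occurs in $\cT$. We use the norm
\begin{align*}
\tn U_r={}&\e^{-4/5}\bigl(\|W\|_{\infty,r}+\|W_X\|_{*,r}\bigr)
+\e^{-3/5}\bigl(\|\nabla_\mu E_1\|_{*,r}+\|\nabla_\mu O\|_{*,r}\bigr)\\
&+\e^{-2/5}\|\vt_1\|_{1,r}+\e^{-1/5}\|\theta_1\|_{1,r},
\end{align*}
and we assume for now that
\begin{equation}\label{eq:small}
t_*\leq\e,\qquad(\e P)^{-1}\leq\e,\qquad\gamma\leq1.
\end{equation}

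Let $3\leq r<r_0$ and $\tn U_r\leq1$. By Lemma \ref{l:linear} and
\eqref{eq:rules}, we have bounds $n^C$ for $\Phi$ in $\|\cdot\|_{\infty,r}$, for
$\nabla_\mu\Phi$ in $\|\cdot\|_{*,r}$, for $\bar\theta$ in $\|\cdot\|_{\infty,r-1}$, and for
$\bar\theta_X,\vt$ in $\|\cdot\|_{1,r-1}$. We estimate the components of $\cT U$ at
order $r-3$.
\begin{itemize}
\item Each term of $\hat W$ carries $t_*$ or $\e$, and each term of $\hat W_X$ has
a factor in $L^*$. So both are bounded by $n^C\e$.
\item Each term of $G_0$ and $G_1$ has one factor in $L^*$ and the others in
$L^\infty$, and carries $\e$, $(\e P)^{-1}$, $W$ or $W_X$. By (a),
$\nabla_\mu\hat E_1$ and $\nabla_\mu\hat O$ are bounded by $n^C\e^{4/5}$.
\item Each term of $\hat\vt_1$ has a factor in $L^1$ coming from $\bar\theta_X$ or
$\vt$, and carries $\e$, $W$ or $\Phi-\Phi_0$. By (b), it is bounded by
$n^C\e^{3/5}$.
\item By (c), $\hat\theta_1$ is bounded by $n^C\e^{2/5}$.
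\end{itemize}
In each case we gain $\e^{1/5}$ over the weight in $\tn{\cdot}$. As $\cT$ is a
polynomial map of bounded degree and the bounds hold monomial by monomial, they
apply to differences too. Thus, for $U,U'$ in the unit ball of $\tn{\cdot}_r$,
\begin{equation}\label{eq:contr}
\tn{\cT U}_{r-3}\leq n^{C_1}\e^{1/5},\qquad
\tn{\cT U-\cT U'}_{r-3}\leq n^{C_1}\e^{1/5}\tn{U-U'}_r,
\end{equation}
with an absolute constant $C_1$ that does not depend on $\e$.

We now fix $\e=n^{-A''}$, with $A''\geq5(C_1+1)$ a large absolute constant, and we
require that $q\geq3A''+1$. Then \eqref{eq:m} gives $t_*\leq Cn^{2A''-q}$, so
\eqref{eq:small} holds for large $n$. \emph{This is the only place where the
logarithm in \eqref{eq:m} is used.}

Let $U=\cT^{n^2}0$ be the $n^2$-th iterate of $0$. It is smooth, and it is a
trigonometric polynomial in $\vp$. Since $r_0=n^3$, \eqref{eq:contr} implies
\begin{equation}\label{eq:U}
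\tn U_{n^2}\leq1,\qquad\tn{U-\cT U}_{n^2}\leq n^{-n^2}.
\end{equation}
Two structural properties follow by induction on the iterates. First, $\cR^{-1}$
and $K$ act at fixed $s$, so $\Phi$ and $\vt$ vanish for $s$ outside the support of
$a$. Hence $\bar\theta=\Theta$ and $W=t_*s\Theta$ near $s=0$, and the fields
\eqref{eq:ansatz} do not depend on $y$ for $s\geq1/2$. Second, under
$(X,\vp)\mapsto(-X,\vp+\pi)$ the functions $E,O$ change sign, while
$W,\bar\theta,\vt$ are invariant. Hence $W$ and $\bar\theta$ are even in $X$.

\subsubsection*{4. The forces}
Call a function \emph{negligible} if, for each $k$, its $C^k$ norm in the variables
$(t,x,y)$ is at most $e^{-n^2}$ for $n$ large depending on $k$ and $c_0$. Each of $N$,
$P$, $t_*^{-1}$ and $\lambda^{-1}$ is at most $\exp(Cn\log n)$.

Define $(\theta,u)$ by \eqref{eq:ansatz}. The errors in the four equations
\eqref{eq:sys} are
$$
(\pa_s-a^2L_d)(\theta_1-\hat\theta_1),\quad K^{-1}(\vt_1-\hat\vt_1),\quad
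\pa_s(W-\hat W),\quad\pa_\vp\cR\bigl(E_1-\hat E_1+\gamma(O-\hat O)\bigr).
$$
By \eqref{eq:U}, \eqref{eq:rules} and $m(jP)\leq Cj^2P^2$, they are negligible, and
they remain so once the factors $t_*^{-1}$, $\e P$, $\e PN$ are restored. Let $g$
be the error in the temperature equation, $f_1(t,x)$ the error in the averaged
equation for $u^2$, and $f_2$ the error in the fluctuation of the vorticity equation.
Set
$$
f=f_0+f_1e_2-(\pa_y^{-1}f_2)\,e_1.
$$
The field $\pa_tu+u\cdot\nabla u-\theta e_2-f$ has a curl-free fluctuation, its second
component has zero average in $y$, and its first component has zero integral on
$\T^2$. So it is a periodic gradient, and \eqref{eq:B} holds. Finally, by
\eqref{eq:f0} and $t_*^{-1}\leq P$,
$$
\|f_0\|_{C^k}\leq n^{C(k+1)}P^{k+2}h\leq n^{C(k+1)}2^{n(k+2)}n^{-n}.
$$
This gives (iv) for the solution constructed so far.

\subsubsection*{5. Return to a free shear flow}
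Let $\Theta^\sharp$ and $V^\sharp$ be the truncations of the Fourier series in $x$ of
$\bar\theta(1)$ and $V+W(1)$ at the degree $n^4N$. These two functions are bounded by
$n^C$ in $\|\cdot\|_{\infty,r}$ with $r=n^2-1$. Their Fourier coefficient of index
$\xi$ is therefore at most $n^C(rN/|\xi|)^r$, and the truncation errors are
negligible.

For $s\in[1/2,1]$, the quantities $\bar\theta_s$ and $W_s-t_*\bar\theta$ are
negligible. So on that interval $(\theta,u)$ differs by a negligible amount from the free shear
flow with state $(\Theta^\sharp,V^\sharp)$ at $t_*$. We pass from the former to the
latter with a fixed cut-off in $s\in[2/3,5/6]$. There the forces are
$g=\pa_t\theta$ and $f=(\pa_tu^2-\theta)e_2$, which are negligible. This proves (i)
and (iv).

Up to negligible terms, $R_1=\theta_1(1)$ and $R_2=W(1)$. By \eqref{eq:U}, the
left-hand side of (ii), as well as $|u-Ve_2|$ and $|\theta-\theta_0|$, is at most
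$n^C\e^{1/5}$, with $C$ independent of $\e$. As $|\theta_0|\leq10$, (ii) and (iii) hold
if $A''$ is large enough. Proposition \ref{p:wave} is proved.\qed

\subsection{The blow-up result}\label{ss:end}

We can now prove Theorem \ref{th:1}. Fix a large $n_0$ with
$\sum_{n\geq n_0}2n^{-2}<T$. A first profile is given by the Fej\'er kernel
$$
\Theta=V=\Bigl(\frac{\sin(kx/2)}{k\sin(x/2)}\Bigr)^2,\qquad
k=n_0^{n_0},\qquad h=\frac{\sqrt{24\rho_{n_0}}}k\cdotp
$$
Indeed, $\Theta$ has degree less than $k$, maximum $1$ and integral $2\pi/k$, so
Bernstein's inequality gives (P1) and (P2). Moreover $1-\Theta\leq k^2x^2/12$, with
asymptotic equality for $|x|\leq h$, $\Theta$ decreases on $[0,2\pi/k]$, and
$\Theta\leq\pi^2/(kx)^2$. This gives (P3) and (P4).

From a profile of rank $n$ and width $h_n$, we run the solution of Proposition
\ref{p:wave} with the $\sigma$ of Proposition \ref{p:sharp}, and then the free
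shear flow for a time $n^{-2}$. We reach a profile of rank $n+1$ in a time at most
$2n^{-2}$. Let these steps occupy consecutive intervals $[t_n,t_{n+1}]$, with
$t_{n_0}>0$ chosen so that $t_n\to T$. On $[0,t_{n_0}]$, we multiply the free shear
flow that has the first profile as its state at $t_{n_0}$ by a time cut-off, equal to
$0$ near $0$ and to $1$ near $t_{n_0}$, and we read the forces off the equations.

The resulting solution is smooth on $[0,T)$, and it is bounded by (iii) and (P1).
By (iv), every derivative of $f$ and $g$ tends to zero uniformly as $t\to T$. The
assertion on $\theta$ is (P4), with $x_n=n^{14}h_n$.

Finally, for all $t\in[t_n,t_{n+1}]$ and $y\in\T$,
$$
u^2(t,0,y)-u^2(t,h_n,y)\geq\rho_n/2.
$$
While the wave is on, this follows from (P3) and (iii). Afterwards the left-hand
side increases, because $\Theta^\sharp(0)>\Theta^\sharp(h_n)$ by (P4) at rank $n+1$. So the
integral of $\omega(t)$ over $[0,h_n]\times\T$ has modulus at least $\pi\rho_n$, and
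H\"older's inequality yields
$$
\|\omega(t)\|_{L^p}\geq C^{-1}n^{-14}h_n^{1/p-1}\geq C^{-1}n^{n(1-1/p)-14}.
$$
This tends to infinity for all $p>1$.\qed

\begin{remark}
If $m(k)=\kappa|k|^\beta$ with $1\leq\beta<2$, Theorem \ref{th:1} remains true with a
vertical viscosity $\nu|\pa_y|^\alpha u$ in the velocity equation, provided that
$0<\alpha<2-\beta$. The only change is an additional term
$\nu\kappa\,\e^{-1}P^{\alpha+\beta-2}|\pa_\vp|^\alpha\nabla_\mu\Phi$ in $G_1$, whose
coefficient is less than $\e$ for large $n$.
\end{remark}

\section{The case of the classical vertical diffusivity}\label{s:full}

Here we prove Theorem \ref{th:2}. In the $L^2$ estimate for $\nabla\theta$, the
dissipation does not control the term $\int\pa_xu^2\,\theta_x\theta_y$. Following
Bernstein's classical method for gradient bounds, we insert a weight depending on
$\theta$. It produces the additional good term $\int\theta_y^2|\nabla\theta|^2$.

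By the maximum principle, $|\theta|\leq M$ with $M$ depending only on the data, $g$
and $T$. Let $\varrho=1+M^2-\theta^2\in[1,1+M^2]$ and
$\mathcal P=\pa_t+u\cdot\nabla-\kappa\pa_y^2$. We have
$$
\mathcal P\varrho=2\kappa\theta_y^2-2\theta g,\qquad
\mathcal P\pa_i\theta=-\pa_iu\cdot\nabla\theta+\pa_ig,
$$
and the chain rule gives
$$
\mathcal P\frac{|\nabla\theta|^2}\varrho
=\frac{2\nabla\theta\cdot\mathcal P\nabla\theta}\varrho
-\frac{|\nabla\theta|^2}{\varrho^2}\mathcal P\varrho
-\frac{2\kappa}\varrho\Bigl|\nabla\theta_y-\frac{\varrho_y}\varrho\nabla\theta\Bigr|^2.
$$
Set $\mathcal D^2=\|\nabla\theta_y\|_{L^2}^2+\|\theta_y\nabla\theta\|_{L^2}^2$. Since
$|\varrho_y|\leq2M|\theta_y|$, integration over $\T^2$ leads to
$$
\frac d{dt}\int\frac{|\nabla\theta|^2}\varrho+C^{-1}\mathcal D^2\leq
-2\sum_{i,j}\int\frac{\pa_iu^j\,\pa_i\theta\,\pa_j\theta}\varrho
+C\bigl(1+\|\nabla\theta\|_{L^2}^2\bigr).
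$$
The three terms of the sum that contain $\theta_y$ are bounded by
$C\|\nabla u\|_{L^2}\mathcal D=C\|\omega\|_{L^2}\mathcal D$. For the fourth, we use
$\pa_xu^1=-\pa_yu^2$ to write
$$
\Bigl|\int\frac{\pa_xu^1\,\theta_x^2}\varrho\Bigr|
=\Bigl|\int u^2\,\pa_y\Bigl(\frac{\theta_x^2}\varrho\Bigr)\Bigr|
\leq C\|u^2\|_{L^\infty}\|\nabla\theta\|_{L^2}\mathcal D.
$$
The vorticity equation gives
$\frac d{dt}\|\omega\|_{L^2}^2\leq C(1+\|\omega\|_{L^2}^2+\|\nabla\theta\|_{L^2}^2)$.
By Young's inequality, the quantity
$\mathcal E=1+\|\omega\|_{L^2}^2+\int|\nabla\theta|^2/\varrho$ thus satisfies
$\mathcal E'\leq C(1+\|u^2\|_{L^\infty}^2)\mathcal E$, and Gronwall's lemma
concludes the proof.\qed

\section{Appendix}

\subsection{An inequality for one-dimensional diffusions}

\begin{lemma}\label{l:analytic}
Let $D$ be smooth and positive on $\T$, and let $L=\pa_xD\pa_x$. There is an absolute
constant $C$ such that, for $\sigma>0$ and $p\in\{1,\infty\}$,
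$$
\|Le^{\sigma L}\|_{L^p\to L^p}\leq\frac C\sigma\log\Bigl(2+\frac1{\sigma\min D}\Bigr).
$$
\end{lemma}

\begin{proof}
By duality it suffices to take $p=\infty$. Let $|H|\leq1$ and $x\in\T$. The function
$F(z)=e^{zL}H(x)$ is holomorphic for $\operatorname{Re}z>0$, and $|F|\leq1$ on the real
axis. The spectral theorem gives $\|e^{zL}H\|_{L^2}\leq C$ and
$\min D\,\|\pa_xe^{zL}H\|_{L^2}^2\leq C/\operatorname{Re}z$. Hence
$|F|\leq M:=C(2+1/(\sigma\min D))$ on the disc $|z-\sigma|\leq\sigma/2$. The
two-constants theorem in each half of this disc yields
$\log|F(z)|\leq C\sigma^{-1}|z-\sigma|\log M$. It remains to apply Cauchy's
inequality on the circle $|z-\sigma|=\sigma/(4\log M)$.
\end{proof}

\subsection{Proof of Lemma \ref{l:linear}}

In Steps 1 to 3, the exponents in $n^C$ do not depend on $A$, and primes denote
derivatives in $X$.

\subsubsection*{1. The coefficients}
For a function of $X$, put
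$[F]=\sum_{i=1}^{2r_0}\|F^{(i)}\|_{L^\infty}/i!$. Comparing Taylor coefficients, we get
\begin{equation}\label{eq:br}
\begin{gathered}
{[FG]}\leq[F]\|G\|_{L^\infty}+\|F\|_{L^\infty}[G]+[F][G],\\
[1/F]\leq2[F]/\min|F|^2\quad\hbox{if }2[F]\leq\min|F|.
\end{gathered}
\end{equation}
As functions of $X$, $\Theta$ and $w$ have their spectrum in $[-1,1]$. Bernstein's
inequality $\|F'\|\leq\|F\|$ holds for such functions in any translation invariant norm.
So (P1) and (P2) give
\begin{equation}\label{eq:coef}
[w]\leq2n^{1300-A},\qquad\|w'\|_{*,r}+\|\Theta'\|_{1,r}\leq C\quad\hbox{for all }r.
\end{equation}
Since $m$ is nondecreasing, $|1/K_j|\geq\max(1,|j|\eta/\chi)$, whereas
$[1/K_j]=|j|[w]/\chi$. If $A$ is large, \eqref{eq:br} then gives $[K_j]\leq1$. As
$|K_j|\leq1$, this proves (b).

\subsubsection*{2. The Rayleigh equation}
Let $k\geq\mu$ and consider the periodic problem
\begin{equation}\label{eq:ode}
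Y'=k(\cA Y+H),\qquad\cA=\begin{pmatrix}0&w^{-2}\\w^2&0\end{pmatrix}.
\end{equation}
We may assume that $Y,H$ are real. The function $Q(Y)=Y_1Y_2/|Y|$ is Lipschitz, with
$|Q|\leq|Y|/2$ and $\nabla Q=(Y_2^3,Y_1^3)/|Y|^3$. Hence, almost everywhere,
$$
Q(Y)'\geq k\Bigl(\frac{w^{-2}Y_2^4+w^2Y_1^4}{|Y|^3}-|H|\Bigr)
\geq k\Bigl(\frac{\eta^2}2|Y|-|H|\Bigr).
$$
Given an interval $I$ of length $1/\mu$, multiply by
$\varpi=\exp(-\eta^2\mu\operatorname{dist}(X,I)/2)$ and integrate by parts. This gives
$\frac{\eta^2}4\int\varpi|Y|\leq\int\varpi|H|$, so that
$\|Y\|_{L^*}\leq C\eta^{-4}\|H\|_{L^*}$. In particular \eqref{eq:ode} is uniquely
solvable. Differentiating \eqref{eq:ode}, we find for $r\leq2r_0$
$$
\|Y\|_{*,r}\leq C\eta^{-4}\bigl(\|H\|_{*,r}+[\cA]\,\|Y\|_{*,r}\bigr).
$$
By \eqref{eq:br} and \eqref{eq:coef}, $[\cA]\leq n^{C-A}$. So for large $A$, uniformly in
$k\geq\mu$,
\begin{equation}\label{eq:Y}
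\|Y\|_{*,r}\leq n^C\|H\|_{*,r}.
\end{equation}

Write $\Phi=w\Psi$. For the mode $j\neq0$, the equation $\cR\Phi=\dv_\mu G$ is
\eqref{eq:ode} with
$$
k=\mu|j|,\qquad Y=(k\Psi_j,\ w^2\Psi_j'-G_j^1),\qquad
H=\bigl(w^{-2}G_j^1,\ i\operatorname{sgn}(j)G_j^2\bigr).
$$
Thus $\|\nabla_\mu\Psi\|_{*,r}$, and with it $\|\Psi\|_{\infty,r}$, is at most
$n^C\|G\|_{*,r}$. Since $\nabla_\mu\Phi=w\nabla_\mu\Psi+\Psi w'e_1$, (a) follows from
\eqref{eq:coef}.

Likewise, \eqref{eq:Z} is \eqref{eq:ode} with $k=\mu$, $Y=(\mu Z,w^2Z')$ and
$H=(0,-\mu)$, for which $\|H\|_{*,r}=1$. So $\|Y\|_{*,r}\leq n^C$, and then
$\|Y\|_{\infty,r}\leq\mu n^C$ by \eqref{eq:rules} and \eqref{eq:ode}. As
$\mu\leq(2/n)^n$, we deduce from \eqref{eq:br} and \eqref{eq:coef} that
\begin{equation}\label{eq:dsmall}
\|\nabla_\mu(wZ\cos\vp)\|_{*,r_0}\leq n^C,\qquad[d]+[1/d]\leq n^{C-A}.
\end{equation}

\subsubsection*{3. The semigroup}
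We claim that, for large $A$ and for $F_0=F_0(X)$,
\begin{equation}\label{eq:semi}
\|e^{\tau L_d}F_0\|_{1,r}\leq n^C\|F_0\|_{1,r}\quad\hbox{for all }\tau\geq0,\ r\leq r_0.
\end{equation}
For large times we use the smoothing effect. On an interval $I$ of length between
$1$ and $2$, a real function satisfies $\inf_I|F'|\leq4\int_I|F|$. Summing over a
partition of the circle, we get $\|dF'\|_{L^1}\leq n^C\|F\|_{L^1}+2\|L_dF\|_{L^1}$.
Therefore, for $2\leq r\leq r_0+1$,
\begin{align*}
\|F\|_{1,r}&\leq\|F\|_{L^1}+\|1/d\|_{\infty,r}\bigl(\|dF'\|_{L^1}+\|L_dF\|_{1,r-2}\bigr)\\
&\leq B\bigl(\|F\|_{L^1}+\|L_dF\|_{1,r-2}\bigr)
\end{align*}
with $B=n^C$. Iterating, $\|F\|_{1,r_0}\leq\sum_{i\leq r_0}B^{i+1}\|L_d^iF\|_{L^1}$. Now
$L_d=N^{-2}\pa_xd\,\pa_x$, so Lemma \ref{l:analytic} gives
$\|L_d^ie^{\tau L_d}\|_{L^1\to L^1}\leq(in^2/\tau)^i$ for $\tau\geq i$. Hence
$$
\|e^{\tau L_d}F_0\|_{1,r_0}\leq2B\|F_0\|_{L^1}\quad\hbox{for }\tau\geq\tau_1:=2Br_0n^2.
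$$
For small times, we differentiate the equation. If $F=e^{\tau L_d}F_0$, then
$$
\pa_\tau F^{(i)}=L_dF^{(i)}+i\,d'\,\pa_XF^{(i)}
+\sum_{l=2}^{i+1}\binom{i+1}ld^{(l)}F^{(i+2-l)}.
$$
Multiply by $\operatorname{sgn}F^{(i)}/i!$ and integrate. The first term on the right
gives a nonpositive contribution, and the second is integrated by parts. Summing
over $i\leq r$, we obtain
$$
\frac d{d\tau}\|F\|_{1,r}\leq3(r+1)^2[d]\,\|F\|_{1,r}.
$$
By \eqref{eq:dsmall}, $3(r_0+1)^2[d]\,\tau_1\leq1$ if $A$ is large. This proves
\eqref{eq:semi}, and we fix $A$ accordingly.

\subsubsection*{4. Time derivatives}
From now on $\varsigma\leq n^C$, so $\|a\|_{\infty,r_0}\leq n^C$ for any
$\lambda\leq1/r_0$. Let $F$ be as in (c). By Duhamel's formula and \eqref{eq:semi}, the
terms of $\|F\|_{1,r}$ with no derivative in $s$ add up to at most
$n^C\|H\|_{1,r}$. The other terms add up to at most
$$
\|\lambda F_s\|_{1,r-2}\leq\lambda\|a^2L_dF\|_{1,r-2}+\|H\|_{1,r}
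\leq\lambda n^C\|F\|_{1,r}+\|H\|_{1,r},
$$
with $C$ independent of $\lambda$. Taking $\lambda=n^{-A'}$ with $A'$ large gives (c).

Finally, the bound on $\Phi_0$ in (d) follows from \eqref{eq:dsmall}. The bounds on
$\theta_0$ follow from \eqref{eq:coef}, \eqref{eq:rules} and (c), applied to
$F=\theta_0-\Theta$ and $H=a^2L_d\Theta$.\qed

\end{document}
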